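\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Control of eigenfunctions at every scale]{Eigenfunctions on hyperbolic surfaces\\ are controlled at every scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega$ be a subset of a compact hyperbolic surface which contains a ball of radius $\gamma r$ inside every ball of radius $r$. We prove that the $L^2$ mass on $\Omega$ of a normalized Laplace eigenfunction is bounded below uniformly in both the eigenvalue and $r$. For fixed $r$ this is a theorem of Dyatlov and Jin. At scales well between the wavelength and $1$, including all polynomial scales, the lower bound is proportional to the density $\gamma^2$. The main tool is the nonlinear uncertainty principle of Cohen and Dyatlov.
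\end{abstract}

\maketitle

\addtocounter{section}{1}

Throughout, $M$ is a closed connected surface of curvature $-1$ and $\Delta\leq0$ is its Laplacian. For $\gamma,r\in(0,1]$, call a measurable set $\Omega\subset M$ \emph{$(\gamma,r)$-thick} if every ball of radius $r$ contains a ball of radius $\gamma r$ lying in $\Omega$. We ask how much of an eigenfunction is visible on such a set when no relation is assumed between $r$ and the wavelength.

\begin{theo}\label{t:basic}
For each $\gamma\in(0,1]$ there is $c=c(M,\gamma)>0$ such that
$$
\|u\|_{L^2(\Omega)}\geq c\|u\|_{L^2(M)}
$$
for all $r\in(0,1]$, all $(\gamma,r)$-thick sets $\Omega$, and all solutions of $(\Delta+\lambda^2)u=0$.
\end{theo}

The set $\Omega$ may depend on $u$. Choosing in each ball of radius $r/2$ from a covering of $M$ the sub-ball of radius $\gamma r$ of least mass, we see that at every scale a fixed share of the mass of $u$ lies in balls whose sub-balls of radius $\gamma r$ all have comparable mass. Theorem~\ref{t:basic} fails on the round sphere for $r\gg\lambda^{-1/2}$, because of Gaussian beams.

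The two ends of the range of $r$ were known. For fixed $r$, Theorem~\ref{t:basic} is due to Dyatlov--Jin~\cite{DJ}, who used the fractal uncertainty principle of Bourgain--Dyatlov~\cite{BD2}; see~\cite{DJN} for variable curvature. For $r\lesssim\lambda^{-1}$ it is an inequality of Logvinenko--Sereda type~\cite{LS,OP} and holds on any manifold. In between, unique continuation gives constants which are exponentially small in $\lambda r$. Han~\cite{Han} and Hezari--Rivi\`ere~\cite{HR} proved equidistribution at scales $(\log\lambda)^{-c}$ along density one subsequences, and Young~\cite{Young} reached polynomial scales for Hecke--Maass forms under the Lindel\"of hypothesis. We know of no earlier uniform bound at polynomial scales on a general hyperbolic surface.

Theorem~\ref{t:basic} is a special case of the following estimate.

\begin{theo}\label{t:estimate}
For each $\gamma\in(0,1]$ there is $C=C(M,\gamma)$ such that for all $r\in(0,1]$, all $(\gamma,r)$-thick $\Omega$, all $\lambda\geq0$ and all $u\in H^2(M)$,
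\begin{equation}\label{e:estimate}
\|u\|_{L^2}\leq C\|u\|_{L^2(\Omega)}+C\,\frac{\log(2+\lambda)}{1+\lambda}\,\|(\Delta+\lambda^2)u\|_{L^2}.
\end{equation}
\end{theo}

By the resolvent criterion~\cite[Theorem~5.1]{Miller}, the Schr\"odinger equation is therefore observable from $\Omega$ in a time and at a cost which do not depend on $r$. The case of a fixed open set is due to Jin~\cite{Jin}.

Away from the two ends of the range, the mass on $\Omega$ is at least a fixed fraction of what equidistribution would give, even for polynomially small $\gamma$.

\begin{theo}\label{t:density}
There are $c_0,\eta,\theta_0>0$ depending only on $M$ with the following property. Let $(\Delta+\lambda^2)u=0$, $\lambda>0$, and put $\theta:=\max(r,(\lambda r)^{-1})$. If $\theta\leq\theta_0$, $\gamma\geq\theta^\eta$, and $\Omega$ is $(\gamma,r)$-thick, then
$$
\int_\Omega|u|^2\geq c_0\gamma^2\int_M|u|^2 .
$$
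\end{theo}

These results fall short of quantum unique ergodicity. They also do not give a uniform bound on an arbitrary set of positive measure, since such a set can have structure at many scales at once; compare~\cite{LM}. The constants are not effective.

\subsection{Outline of the proof}

Put $h=1/\lambda$ and let $a\geq0$ be a weight supported in $\Omega$ which has mean $1$ at scale $r$. We want to bound $\int a|u|^2$ from below.

If $r\gg h^{1/2}$, we may replace $a$ by its averages along geodesics. By the $L^2$ estimate for the X-ray transform, these are close to $1$ outside about $r^{-1}$ tubes of radius $r$ in $S^*M$, out of $r^{-2}$ in all. If $r\ll h^{1/2}$, multiplication by $a$ turns directions by the angle $\theta=h/r$. A Hilbert--Schmidt estimate then shows that $a-1$ is invisible to the part of $u$ outside about $\theta^{-1}$ tubes of radius $\theta$. The same threshold appears in the microlocal Kakeya--Nikodym bounds of Blair--Sogge~\cite{BS}.

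It remains to show that $u$ cannot concentrate on $\theta^{-1-\kappa}$ tubes of radius $\theta$, for some $\kappa>0$ and all small $\theta\geq h^{1/2}$ (Proposition~\ref{l:gap}). The count $\theta^{-1}$ corresponds to entropy $1/2$. This is exactly the borderline case of the bound of Anantharaman--Nonnenmacher~\cite{An,AN}, which is attained for quantum cat maps~\cite{FND}, so the nonlinearity of the flow has to be used.

To do so we attach to a hypothetical counterexample a random profile, which records the entropy produced along a trajectory during each part of the Ehrenfest time. Equality in the linear uncertainty principle forces the profile to be additive, and forces the entropy rates at its two ends to sum to $1$. This produces a pair of sets which contradicts the nonlinear uncertainty principle of Cohen--Dyatlov~\cite{CD}. That principle is part of their work in progress on the entropy of semiclassical measures, and the idea of using it to pass the value $1/2$ is theirs; see also~\cite{BD1}. What we need here is a statement uniform down to the scale $h^{1/2}$.

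\section{Preliminaries}

\subsection{Bowen balls}

Let $\varphi_t$ be the geodesic flow on $S^*M$, and fix $\varrho_0>0$ small compared to the injectivity radius. For a compact interval $I$ put
$$
d_I(z,z'):=\max_{t\in I}\operatorname{dist}(\varphi_tz,\varphi_tz').
$$
An \emph{$I$-ball} is a $d_I$-ball of radius $\varrho_0$. The map $\varphi_{-t}$ takes $I$-balls to $(I+t)$-balls. If $I=[a,b]$, the image of an $I$-ball under $\varphi_a$ is comparable to a box of size $1\times1\times e^{-|I|}$ in the flow, stable, and unstable directions. Hence, uniformly in the intervals:
\begin{itemize}
\item[(B1)] for each $c>0$, a $d_I$-ball of radius $10\varrho_0$ is covered by $O_c(1)$ $d_I$-balls of radius $c$;
\item[(B2)] if $I\subset I'$, an $I$-ball is covered by $O(e^{|I'|-|I|})$ $I'$-balls, and $S^*M$ is covered by $O(e^{|I|})$ $I$-balls;
\item[(B3)] if $I\cap I'\neq\emptyset$, the intersection of an $I$-ball and an $I'$-ball is covered by $O(1)$ $(I\cup I')$-balls.
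\end{itemize}
In particular, flowing an $I$-ball for a bounded time sweeps out $O(1)$ $I$-balls. A \emph{$\theta$-tube} is a $[-L,L]$-ball with $L=\log(1/\theta)$. It is comparable to the $\theta$-neighborhood of a flow segment of length $\varrho_0$.

\subsection{Operators and propagation}\label{s:calculus}

For large $\lambda$ put
$$
h:=\lambda^{-1},\quad T:=\log\lambda,\quad \Lambda:=(-\Delta-\tfrac14)_+^{1/2},\quad U(t):=e^{-it(\Lambda-\lambda)}.
$$
For $\delta<1/2$, let $S_\delta$ consist of the $h$-dependent functions on $S^*M$ whose derivatives of order $k$ are $O(h^{-\delta k})$. We extend such a function $a$ homogeneously, multiply it by a radial cutoff equal to $1$ near $S^*M$, and quantize it by the left quantization in charts. Thus $\Op(a)f$ vanishes outside the projection of $\supp a$ to $M$. When one symbol is said to equal $1$ near the support of another, the radial cutoffs are taken nested.

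We use the following standard facts, uniformly on bounded subsets of $S_\delta$; see~\cite{Zw} and~\cite[\S3]{DG}. The operators $\Op(a)$ are bounded on $L^2$. Products and adjoints correspond to products and conjugates of symbols up to $O(h^{1/2-\delta})$, and products are $O(h^\infty)$ when the supports are disjoint. Iterating Egorov's theorem for unit times gives, for $|t|\leq sT$ and $\delta+s<1/2$,
\begin{equation}\label{e:egorov}
U(-t)\Op(a)U(t)=\Op(a\circ\varphi_t)+O\big((1+|t|)h^{1/2-\delta-s}\big).
\end{equation}
If $\chi_\nu$ is a bounded family in $S_\delta$ with boundedly overlapping supports, then averaging $\|\Op(\sum\pm\chi_\nu)f\|^2$ over the signs gives $\sum\|\Op(\chi_\nu)f\|^2\lesssim\|f\|^2$. The same holds for the adjoints.

We work with sequences $h\to0$ and suppress the index. A \emph{quasimode} is a sequence $u$ with
\begin{equation}\label{e:quasimode}
\|u\|=1,\quad u=\one_{[\lambda-1,\lambda+1]}(\Lambda)u,\quad \|(\Lambda-\lambda)u\|=o(1/T).
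\end{equation}
Then $U(t)u=u+o(1)$ for $|t|\leq T$. Let $m$ be the Husimi measure of $u$, defined by anti-Wick quantization in charts, projected radially to $S^*M$ and normalized. It is a probability measure, and
\begin{equation}\label{e:husimi}
\langle\Op(a)u,u\rangle=\int a\,dm+O(h^{1/2-\delta}),\quad a\in S_\delta.
\end{equation}

\subsection{Kernels}

Fix $t_0>0$ small compared to the injectivity radius and to $1$. Fix a Schwartz function $0\leq\chi\leq1$ with $\chi(0)=1$ and Fourier transform supported in $(-t_0,t_0)$. For $0\leq t\leq T$, let $K_t$ be the function of $\sqrt{-\Delta-1/4}$ obtained by adding $\chi(s-\lambda)e^{-it(s-\lambda)}$ to its reflection in $s$. Then
$$
K_t=\chi(\Lambda-\lambda)U(t)+O(h^\infty).
$$
The kernel of $K_t$ is the sum over deck transformations of a function $k_t(d)$ of the distance in $\mathbb H^2$, which vanishes for $d>t+t_0$. We write $K:=K_0$.

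For $s\geq1$ the spherical function has the form $\Phi_s(d)=\sum_\pm e^{\pm isd}\alpha_\pm(s,d)$, where
\begin{equation}\label{e:spherical}
|\alpha_\pm|+d\,|\partial_d\alpha_\pm|\lesssim(1+sd)^{-1/2}\quad\text{for }d\leq1.
\end{equation}
For $d\geq1$, $e^{d/2}\alpha_\pm$ is a symbol of order $-1/2$ in $s$, uniformly with all its $d$-derivatives. Insert this in the inversion formula for the spherical transform~\cite{He}. The kernel of $K^2$ becomes
\begin{equation}\label{e:short}
k(d)=\lambda\sum_\pm e^{\pm i\lambda d}q_\pm(d),\quad |q_\pm|+d\,|q_\pm'|\lesssim(1+\lambda d)^{-1/2}.
\end{equation}
Taylor expanding at $s=\lambda$, we also get for $3\leq t\leq T$
\begin{equation}\label{e:long}
k_t(d)=h^{-1/2}e^{-t/2}e^{id/h}a_t(d)+O(h^\infty),
\end{equation}
with $a_t$ supported in $|d-t|\leq1$ and bounded in $C^\infty$. Only $O(1/h)$ deck transformations contribute, so the remainder is negligible on $M$.

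\section{Proof of Theorems~\ref{t:estimate} and~\ref{t:density}}

\subsection{Key estimates}

The first estimate is proved in~\S\ref{s:gap}, using~\S\ref{s:up}.

\begin{prop}\label{l:gap}
There is $\kappa\in(0,1/10]$, depending only on $M$, with the following property. Let $u$ be a quasimode, let $\theta\to0$ with $\theta\geq h^{1/2}$, and let $Z\subset S^*M$ be covered by $\theta^{-1-\kappa}$ $\theta$-tubes. Then $\limsup m(Z)\leq1-\kappa$.
\end{prop}

Put $\eta:=\kappa/100$. The second estimate is deduced from the first in~\S\ref{s:weights}.

\begin{prop}\label{l:weights}
Assume that $\theta:=\max(r,h/r)\to0$ and $\theta^\eta\leq\gamma\leq1$. Let $u$ be a quasimode with $\|(\Lambda-\lambda)u\|=o(\gamma^2/T)$, and let $a\geq0$ be functions on $M$ with
\begin{equation}\label{e:weight}
|\nabla^ka|\leq C_k\gamma^{-2}(\gamma r)^{-k},\qquad \|a-1\|_{H^{-1/2}}^2\leq C\gamma^{-4}r.
\end{equation}
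Then $\liminf\int a|u|^2\geq\kappa/2$.
\end{prop}

Thick sets carry such weights:

\begin{lemm}\label{l:weight}
If $r$ is small and $\Omega$ is $(\gamma,r)$-thick, there is a function $a$ satisfying~\eqref{e:weight} and $0\leq a\leq C\gamma^{-2}\one_\Omega$, with constants depending only on $M$.
\end{lemm}

\begin{proof}
Take a maximal $r$-separated set $\{x_k\}$ and a partition of unity $\psi_k$ at scale $r$ subordinate to the balls $B_k=B(x_k,2r)$. Let $a_k\geq0$ be a bump function on a ball of radius $\gamma r$ in $\Omega\cap B(x_k,r)$, with $\int a_k=\int\psi_k$. Put $a:=\sum a_k$. The pointwise bounds are clear. Since $a_k-\psi_k$ has mean zero, the Poincar\'e inequality on each $B_k$ gives $\|a-1\|_{H^{-1}}\lesssim\gamma^{-2}r$. Interpolate with $\|a-1\|_{L^2}\lesssim\gamma^{-2}$.
\end{proof}

\subsection{End of the proof}

Consider any sequence of normalized eigenfunctions and thick sets as in Theorem~\ref{t:density} with $\theta\to0$. Then $h\leq\theta^2\to0$ and $\|(\Lambda-\lambda)u\|=O(h)$, while $\gamma\geq h^{\eta/2}$. Lemma~\ref{l:weight} and Proposition~\ref{l:weights} give $\liminf\gamma^{-2}\int_\Omega|u|^2\geq\kappa/(2C)$. This proves Theorem~\ref{t:density}.

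Suppose that Theorem~\ref{t:estimate} fails for some $\gamma$. Then there is a sequence of $r,\Omega,\lambda,u$ with
$$
\|u\|=1,\quad \|u\|_{L^2(\Omega)}\to0,\quad \|(\Delta+\lambda^2)u\|=o\Big(\frac{1+\lambda}{\log(2+\lambda)}\Big).
$$
After passing to a subsequence we are in one of three cases.

\emph{1. $r$ is bounded below.} We may assume that all the sets $\Omega$ contain a fixed ball. If $\lambda$ is bounded, a subsequence of $u$ converges to an eigenfunction vanishing on this ball, which is impossible. If $\lambda\to\infty$, we contradict~\cite[Theorem~2]{DJ}, which gives~\eqref{e:estimate} for a fixed nonempty open set and large $\lambda$.

\emph{2. $r\to0$ and $\lambda r\to\omega<\infty$.} Then $f:=r^2(\Delta+\lambda^2)u\to0$ in $L^2$. Cover $M$ by balls of radius $r$ whose doubles have bounded overlap. By pigeonholing, one of these balls $B$ satisfies $\|u\|_{L^2(B)}\neq0$ and
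$$
\|u\|_{L^2(2B)}\lesssim\|u\|_{L^2(B)},\qquad \|u\|_{L^2(\Omega\cap B)}+\|f\|_{L^2(2B)}=o(\|u\|_{L^2(B)}).
$$
Rescale $B$ to unit size and normalize. By interior elliptic estimates, a subsequence converges to a nonzero solution of $(\Delta+\omega^2)v=0$ on a Euclidean disk which vanishes on a smaller disk. This contradicts analyticity.

\emph{3. $r\to0$ and $\lambda r\to\infty$.} Now $\|(\Lambda-\lambda)u\|=o(1/T)$. Projecting to $|\Lambda-\lambda|\leq1$ and normalizing changes $u$ by $o(1)$ and produces a quasimode. Lemma~\ref{l:weight} and Proposition~\ref{l:weights} then contradict $\|u\|_{L^2(\Omega)}\to0$.

\section{Oscillating weights}\label{s:weights}

In this section we prove Proposition~\ref{l:weights}. Put $b:=a-1$ and note that $\gamma^{-2}\leq h^{-\eta}$. Passing to subsequences, we treat the cases $r\geq h^{1/2-10\eta}$ and $r<h^{1/2-10\eta}$ separately.

\subsection{Two $L^2$ estimates}

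Fix an even function $0\leq\beta_0\in C_0^\infty((-t_0,t_0))$ of integral $1$. For $f$ a function on $M$, viewed as a function on $S^*M$, put $\mathcal Xf:=\int\beta_0(t)f\circ\varphi_t\,dt$.

\begin{lemm}\label{l:L2}
For real $f$ we have $\|\mathcal Xf\|^2_{L^2(S^*M)}\lesssim\|f\|^2_{H^{-1/2}}$. If moreover $f=\one_{[0,\lambda]}(\Lambda)f$, then $\|KfK\|^2_{\mathrm{HS}}\lesssim\lambda\|f\|^2_{H^{-1/2}}$.
\end{lemm}

\begin{proof}
We have $\|KfK\|_{\mathrm{HS}}^2=\iint f(x)f(y)|k(d(x,y))|^2\,dx\,dy$. Thus both $\|\mathcal Xf\|^2$ and $\lambda^{-1}\|KfK\|^2_{\mathrm{HS}}$ are quadratic forms of superpositions of circular means. On the eigenspace with spectral parameter $s$, such a superposition acts by the number
$$
n(s)=\int_0^1q(d)\Phi_s(d)\,dd.
$$
In the first case $q$ is a multiple of $\beta_0*\beta_0$, and in the second $q=2\pi\lambda^{-1}|k(d)|^2\sinh d$. By~\eqref{e:short},
$$
q=\sum_{j=0,\pm2}e^{ij\lambda d}q_j,\qquad |q_j|+d\,|q_j'|\lesssim1,
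$$
with only $j=0$ present in the first case. Clearly $n(s)=O(1)$. Let $s\geq1$, and in the second case $s\leq\lambda$, so that all the frequencies $j\lambda\pm s$ have absolute value at least $s$. The region $d\leq1/s$ contributes $O(1/s)$. On the rest, one integration by parts using~\eqref{e:spherical} gives
$$
O\Big(\frac1s+\frac1s\int_{1/s}^1(sd)^{-1/2}\,\frac{dd}{d}\Big)=O(1/s).\qedhere
$$
\end{proof}

\subsection{The case $r\geq h^{1/2-10\eta}$}

Here $\theta=r$ and $\gamma^2a\in S_{1/2-9\eta}$. By~\eqref{e:egorov}, \eqref{e:husimi}, and the assumption on $(\Lambda-\lambda)u$,
$$
\int a|u|^2=\int\mathcal Xa\,dm+o(1).
$$
Let $Z:=\{|\mathcal Xb|\geq1/2\}$. The gradient of $\mathcal Xb$ is $O(\gamma^{-3}r^{-1})$, and its derivative along the flow is $O(\gamma^{-2})$. So each point of $Z$ has a neighborhood of length $c\gamma^2$ along the flow and radius $c\gamma^3r$ on which $|\mathcal Xb|\geq1/4$. This neighborhood has volume $\gtrsim\gamma^8r^2$, whereas $\|\mathcal Xb\|^2\lesssim\gamma^{-4}r$ by Lemma~\ref{l:L2}. Hence $Z$ is covered by $O(\gamma^{-12}r^{-1})=O(r^{-1-12\eta})$ $r$-tubes. Since $\mathcal Xa\geq0$ everywhere and $\mathcal Xa\geq1/2$ off $Z$, Proposition~\ref{l:gap} gives $\liminf\int a|u|^2\geq\kappa/2$.

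\subsection{The case $r<h^{1/2-10\eta}$}

Put
$$
\theta_1:=h/r\to0,\qquad \vartheta:=\theta_1^{1-40\eta},\qquad r':=\theta_1^{2\eta}r.
$$
Then $\gamma\geq\theta_1^\eta$ and $\vartheta\geq h^{1/2-10\eta}$.

\emph{Removing the heavy tubes.} Fix a finite partition of unity on $M$ by functions $\zeta$ with supports of diameter at most $t_0$. The geodesic segments near $\supp\zeta$ form a smooth surface. Take a partition of unity at scale $\vartheta$ on this surface, pull it back to $S^*M$, and multiply by $\zeta$. Doing this for every $\zeta$ gives a partition of unity $\chi_\nu$ on $S^*M$.

Choose also $0\leq\tilde\chi_\nu\leq1$ with bounded overlap, equal to $1$ near $\supp\chi_\nu$, supported in $O(1)$ $\vartheta$-tubes, and constant along the flow over the $5t_0$-neighborhood of $\supp\zeta$. All these functions have derivatives of order $k$ of size $O(\vartheta^{-k})$.

Call $\nu$ \emph{heavy} if $\|\Op(\tilde\chi_\nu)u\|^2>\theta_1^{1+5\eta}$. There are $O(\theta_1^{-1-5\eta})=O(\vartheta^{-1-50\eta})$ heavy indices. Put
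$$
g:=\prod_{\nu\text{ heavy}}(1-\tilde\chi_\nu),\qquad w:=\Op(g)u,\qquad w_\nu:=\Op(\chi_\nu)w.
$$
Proposition~\ref{l:gap} gives
\begin{equation}\label{e:g}
\liminf\int g\,dm\geq\kappa.
\end{equation}
For heavy $\nu$ we have $w_\nu=O(h^\infty)$. For the others, $w_\nu=\Op(\chi_\nu)\Op(g)\Op(\tilde\chi_\nu)u+O(h^\infty)$. Therefore
\begin{equation}\label{e:light}
\|w_\nu\|^2\lesssim\theta_1^{1+5\eta}\quad\text{for all }\nu.
\end{equation}

\begin{lemm}\label{l:invisible}
We have $\|KbKw\|\to0$.
\end{lemm}

\begin{proof}
Let $b':=\psi(-r'^2\Delta)b$, where $\psi\in C_0^\infty(\mathbb R)$ is real and equals $1$ near $0$. By~\eqref{e:weight} and the $L^\infty$ bounds for such multipliers,
$$
\|b-b'\|_{L^\infty}\lesssim\gamma^{-2}\Big(\frac{r'}{\gamma r}\Big)^4\to0,\qquad |\nabla^kb'|\lesssim\gamma^{-2}r'^{-k}.
$$
So it suffices to consider $A:=Kb'K$. Since $1/r'=o(\lambda)$, Lemma~\ref{l:L2} gives
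\begin{equation}\label{e:HS}
\|A\|^2_{\mathrm{HS}}\lesssim\lambda\gamma^{-4}r\leq\theta_1^{-1-4\eta}.
\end{equation}
We have $w=\sum w_\nu+O(h^\infty)$. From now on we sum only over the indices belonging to one function $\zeta$. We claim that
\begin{equation}\label{e:block}
\sum_\nu Aw_\nu=\sum_\nu\Op(\tilde\chi_\nu)Aw_\nu+o(1).
\end{equation}
Indeed, $w_\nu=\Op(\tilde\chi_\nu)w_\nu+O(h^\infty)$. So, up to $O(h^\infty)$, the difference of the two sums is the average over independent signs $\epsilon_\nu$ of
$$
[A,\Op(e)]\,w_\epsilon,\qquad e:=\sum\epsilon_\nu\tilde\chi_\nu,\quad w_\epsilon:=\sum\epsilon_\nu w_\nu.
$$
Here $\|w_\epsilon\|\lesssim1$, and $w_\epsilon$ and $b'Kw_\epsilon$ are supported within $t_0$ of $\supp\zeta$. As $e$ is constant along the flow near this set, \eqref{e:egorov} shows that the two terms containing $[K,\Op(e)]$ are $O(\gamma^{-2}h^{10\eta})$.

For the remaining term, rescale $x$ by $\min(r',\vartheta)$ and $\xi$ by $\vartheta$ in charts. Then $\gamma^2b'$ and $e$ become symbols with bounded derivatives, and the semiclassical parameter becomes $h/(\vartheta\min(r',\vartheta))$. Thus
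$$
\|[b',\Op(e)]\|\lesssim\gamma^{-2}\max(\theta_1^{38\eta},h^{20\eta})\to0,
$$
which proves~\eqref{e:block}.

Take $\|f\|=1$ and put $f_\nu:=\Op(\tilde\chi_\nu)^*f$, so that $\sum\|f_\nu\|^2\lesssim1$. For each $\nu$ we have $\langle w_\nu,w_{\nu'}\rangle=O(h^\infty)$ for all but $O(1)$ indices $\nu'$. Hence, by~\eqref{e:light} and~\eqref{e:HS},
$$
\Big|\sum_\nu\langle Aw_\nu,f_\nu\rangle\Big|
\leq\|A\|_{\mathrm{HS}}\Big\|\sum_\nu f_\nu\otimes\overline{w_\nu}\Big\|_{\mathrm{HS}}
\lesssim\|A\|_{\mathrm{HS}}\Big(\sum_\nu\|f_\nu\|^2\|w_\nu\|^2+O(h^\infty)\Big)^{1/2}
\lesssim\theta_1^{\eta/2}.
$$
Together with~\eqref{e:block}, this proves the lemma.
\end{proof}

Put $v:=Kw$. Since $\|u-Ku\|=o(\gamma^2)$, Lemma~\ref{l:invisible} and~\eqref{e:husimi} give
$$
\langle au,v\rangle=\int g\,dm+o(1),\qquad \langle av,v\rangle=\|v\|^2+o(1)\leq\int g\,dm+o(1).
$$
As $a\geq0$, we have $|\langle au,v\rangle|^2\leq\langle au,u\rangle\langle av,v\rangle$. By~\eqref{e:g} we get $\liminf\int a|u|^2\geq\kappa$. This finishes the proof of Proposition~\ref{l:weights}.

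\section{Uncertainty principles}\label{s:up}

From now on we measure time in units of $T$. A \emph{window} is an interval $W=[a,b]\subset[0,1]$, and it stands for the time interval $[(a-\frac12)T,(b-\frac12)T]$. We speak accordingly of $d_W$ and of $W$-balls. Let $N_W(Z)=N_{a,b}(Z)$ be the least number of $W$-balls covering $Z$.

Fix a small $\eps>0$ and put $\delta:=\frac12-\eps$, so that $h^\delta$-tubes are $[\eps,1-\eps]$-balls. Throughout this section
$$
F,F'\in S_\delta,\quad Z:=\supp F,\quad Z':=\supp F',\quad f:=\Op(F)u,\quad f':=\Op(F')u.
$$
Take a partition of unity $\chi_\nu\in S_\delta$ with bounded overlap, each term supported in an $h^\delta$-tube. Modulo $O(h^\infty)$ we have $f=\sum f_\nu$, where $f_\nu:=\Op(\chi_\nu)f$ and $\nu$ runs over the indices with $\supp\chi_\nu\cap Z\neq\emptyset$. Similarly $f'=\sum f'_\mu$. We have $\sum\|f_\nu\|^2\lesssim1$, and $f_\nu$ is supported in a strip of area $O(h^\delta)$.

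Consider lifts of $f_\nu,f'_\mu$ to $\mathbb H^2$ and an amplitude $\alpha$ with bounded derivatives, supported where $d(P,P')\geq1$. There all derivatives of $d$ are bounded. Applying the adjoints of $\Op(\chi_\nu)$ and $\Op(\chi_\mu)$ to the function $e^{id/h}\alpha$, we find by stationary phase that
\begin{equation}\label{e:wkb}
\iint e^{id(P,P')/h}\alpha(P,P')f_\nu(P)\overline{f'_\mu(P')}\,dP\,dP'=O(h^\infty),
\end{equation}
unless some geodesic segment with endpoints in $\supp\alpha$ starts in the lift of $\supp\chi_\nu$ and ends in the lift of $\supp\chi_\mu$.

\subsection{The linear estimate}

The following is a form of the hyperbolic dispersion estimate of~\cite{An,AN}.

\begin{lemm}\label{l:linear}
Fix $0<\tau<1-2\eps$. Assume that $N_{\eps,1-\eps}(Z\cap\mathcal B)\leq N$ for every $[\tau+\eps,1-\eps]$-ball $\mathcal B$, and that $N_{\eps,1-\eps}(Z'\cap\mathcal B')\leq N'$ for every $[\eps,1-\eps-\tau]$-ball $\mathcal B'$. Then
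$$
|\langle K_{\tau T}f,f'\rangle|\lesssim h^{\tau/2-\eps}\sqrt{NN'}+O(h^\infty).
$$
\end{lemm}

\begin{proof}
Say that $\nu$ and $\mu$ are \emph{connected} if a geodesic of length $\tau T+O(1)$ leads from $\supp\chi_\nu$ to $\supp\chi_\mu$. By~\eqref{e:long} and~\eqref{e:wkb}, only connected pairs contribute. The time intervals determined by the two tubes overlap, because $\tau<1-2\eps$. So each pair is connected through $O(1)$ lifts, and
$$
|\langle K_{\tau T}f_\nu,f'_\mu\rangle|\lesssim h^{-1/2}h^{\tau/2}\|f_\nu\|_{L^1}\|f'_\mu\|_{L^1}+O(h^\infty)
\lesssim h^{\tau/2-\eps}\|f_\nu\|\,\|f'_\mu\|+O(h^\infty).
$$
The tubes connected to a given $\mu$ lie in $O(1)$ $[\tau+\eps,1-\eps]$-balls, so there are $O(N)$ of them. Likewise a given $\nu$ is connected to $O(N')$ indices $\mu$. Apply Schur's test.
\end{proof}

\subsection{Reduction to one dimension}

For $Y\subset\mathbb R$, let $Y(\rho)$ be its $\rho$-neighborhood, and let $\mathbf M_\rho(Y)$ be the supremum of $|Y\cap J|$ over intervals $J$ of length $\rho$. We use the same notation on the circle. Consider the operators
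\begin{equation}\label{e:B}
Bv(x)=(2\pi h)^{-1/2}\int e^{i\Theta(x,y)/h}\alpha(x,y)v(y)\,dy,\qquad \Theta(x,y):=2\log\Big|\sin\frac{x-y}2\Big|.
\end{equation}

\begin{lemm}\label{l:reduction}
There are sets $X,Y\subset\mathbb R/2\pi\mathbb Z$ such that
$$
|\langle K_Tf,f'\rangle|\lesssim h^{-\eps}\sup_\alpha\|\one_XB\one_Y\|+O(h^\infty),
$$
where $\alpha$ ranges over a bounded subset of $C_0^\infty(\{x\neq y\})$. For $0\leq\sigma\leq1$ they satisfy
\begin{equation}\label{e:XY}
\begin{gathered}
\mathbf M_{h^\sigma}(Y)\lesssim h^{1-3\eps}N_{0,1-\sigma}(Z),\qquad |Y(h^\sigma)|\lesssim h^{\sigma-3\eps}N_{1-\sigma,1}(Z),\\
|X|\lesssim h^{1-3\eps}N_{0,1}(Z').
\end{gathered}
\end{equation}
\end{lemm}

\begin{proof}
Take $\psi\in C_0^\infty(\mathbb H^2)$ whose translates by the deck group sum to $1$. Denote by $\operatorname{mid}(P,P')$ the midpoint of the segment $PP'$. Lifting $f,f'$ to $\mathbb H^2$, we have
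\begin{equation}\label{e:unfold}
\langle K_Tf,f'\rangle=\iint\psi(\operatorname{mid}(P,P'))\,k_T(d(P,P'))f(P)\overline{f'(P')}\,dP\,dP'.
\end{equation}
Replace $k_T$ by the main term in~\eqref{e:long}. Use polar coordinates $P=(\rho,y)$, $P'=(\rho',x)$ about a fixed point $o$. On the support of the integrand the segment $PP'$ passes within $O(1)$ of $o$, we have $\rho,\rho'=T/2+O(1)$, and $x-y$ stays away from $0$. The law of cosines reads
$$
\cosh d=\cosh(\rho+\rho')\sin^2\frac{x-y}2+\cosh(\rho-\rho')\cos^2\frac{x-y}2 .
$$
Hence $d=\rho+\rho'+\Theta(x,y)+hR$, where $R$ has bounded derivatives in $(\rho,\rho',x,y)$. So does the midpoint, which in the hyperboloid model equals $(P+P')/(2\cosh(d/2))$. The area element is comparable to $h^{-1/2}d\rho\,dy$.

It follows that if $f,f'$ are replaced by functions $G,G'$ supported in $\{y\in Y\}$ and $\{x\in X\}$, the integral is
$$
O\Big(\sup_\alpha\|\one_XB\one_Y\|\cdot\|G\|_{L^2(\mathbb H^2)}\|G'\|_{L^2(\mathbb H^2)}\Big).
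$$

Write the lift of $f$ as the sum of all the lifts of the functions $f_\nu$. By~\eqref{e:wkb} we may discard all but those lifts whose tube contains a covector at distance $T/2+O(1)$ from $o$ pointing to within $O(1)$ of $o$. Let $G$ be the sum of the remaining ones.

The image of a tube under $\varphi_{T/2}$ is covered by $O(h^{-\eps})$ unit balls, so $O(h^{-\eps})$ lifts remain for each $\nu$. Each remaining tube is within $O(h^\delta)$ of a segment of an inward radial geodesic. Thus their projections to $\mathbb H^2$ have bounded overlap, and each subtends an angle $O(h^{1-\eps})$ at $o$. In particular $\|G\|^2\lesssim h^{-\eps}$. Let $Y$ be the union of these angular arcs. Define $G'$ and $X$ in the same way, with outward geodesics. This gives the norm estimate.

Let $z_y\in S^*M$ be the projection of the inward radial covector at $(T/2,y)$. It reaches $o$ at the end of the window $[0,1]$. The map $y\mapsto z_y$ takes an arc of length $h^\sigma$ into $O(1)$ $[1-\sigma,1]$-balls, and the preimage of such a ball is covered by $O(1)$ arcs of length $h^\sigma$. By (B3), the points $y$ in an arc of length $h^\sigma$ for which $z_y$ lies in a given $[0,1-\sigma]$-ball are covered by $O(1)$ arcs of length $h$.

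Finally, $Y$ lies within $O(h^{1-\eps})$ of the set of $y$ for which $z_y$ belongs to a bounded enlargement of a tube meeting $Z$. By (B2), passing from $Z$ to the union of these enlarged tubes multiplies each $N_W$ by $O(h^{-2\eps})$. This proves the bounds on $Y$. The bound on $X$ follows by reversing time.
\end{proof}

\subsection{The nonlinear estimate}

We quote~\cite[Theorem~1.1]{CD}. It applies to operators of the form~\eqref{e:B} whose phase satisfies $\partial_x\partial_y\Theta\neq0$ and $\partial_x\partial_y\log|\partial_x\partial_y\Theta|\neq0$. For our phase $\partial_x\partial_y\Theta=\frac12e^{-\Theta}$, so both conditions hold. One passes from the circle to $\mathbb R$ by a partition of unity.

\begin{prop}[Cohen--Dyatlov]\label{l:nup}
For each $\zeta\in(0,0.1]$ there is $\beta\in(0,\zeta/2]$ such that the following holds for all $\epsilon_0\in(0,0.1\beta]$. Suppose that $X,Y\subset\mathbb R$ and $\mathfrak m>0$ satisfy
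\begin{gather*}
\mathbf M_{|Y(h^{1/2})|}(Y)\leq C_0h^\zeta\mathfrak m,\qquad \mathbf M_{h^\beta}(Y)\leq C_0h^{33\epsilon_0}\mathfrak m,\\
\mathbf M_\rho(Y)\leq C_0\rho^{1-\zeta}h^{\zeta-\beta}\ \text{ for }\rho\in[h,h^{1/2}],\qquad |X|\,\mathfrak m\leq C_0h^{1-\epsilon_0},\qquad |Y|\leq\mathfrak m.
\end{gather*}
Then $\|\one_XB\one_Y\|\leq Ch^{\epsilon_0}$, where $C$ depends only on $\zeta,\epsilon_0,C_0,\Theta$, a compact set containing $\supp\alpha$, and finitely many seminorms of $\alpha$.
\end{prop}

A \emph{profile} is a function of windows of the form $H(a,b)=\int_a^be(t)\,dt$ with $0\leq e\leq1$. We call it \emph{nondegenerate} if for some $\zeta_1\in(0,0.1)$ and all $x\in[0,1]$
\begin{equation}\label{e:nondeg}
H(0,x)\leq(1-\zeta_1)x,\qquad H(1-x,1)\geq\zeta_1x,\qquad H(\tfrac12,1)\leq\tfrac12-\zeta_1.
\end{equation}

\begin{lemm}\label{l:nonlinear}
For each nondegenerate profile $H^*$ there is $\eps_1>0$ such that, if $\eps\leq\eps_1$ and
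$$
N_W(Z)\lesssim h^{-H^*(W)-\eps_1}\ \text{ for all }W,\qquad N_{0,1}(Z')\lesssim h^{H^*(0,1)-1-\eps_1},
$$
then $\langle K_Tf,f'\rangle\to0$.
\end{lemm}

\begin{proof}
Put $\zeta:=\zeta_1^2/2$, take $\beta$ from Proposition~\ref{l:nup}, and put
$$
\epsilon_0:=\zeta_1\beta/33,\qquad \eps_1:=\epsilon_0/8,\qquad \mathfrak m:=Ch^{1-H^*(0,1)-4\eps_1}.
$$
By~\eqref{e:XY} and~\eqref{e:nondeg}, for large $C$ we have $|Y|\leq\mathfrak m$ and
$$
\mathbf M_{h^\sigma}(Y)\lesssim h^{H^*(1-\sigma,1)}\mathfrak m\leq h^{\zeta_1\sigma}\mathfrak m,\qquad |Y(h^{1/2})|\lesssim h^{\zeta_1-4\eps_1}\leq h^{\zeta_1/2}.
$$
Taking $\sigma=\zeta_1/2$ and $\sigma=\beta$ gives the first two conditions of Proposition~\ref{l:nup}. The third follows from
$$
\mathbf M_{h^\sigma}(Y)\lesssim h^{1-(1-\zeta_1)(1-\sigma)-4\eps_1}\leq h^{\sigma(1-\zeta)+\zeta-\beta}.
$$
Finally $|X|\,\mathfrak m\lesssim h^{1-8\eps_1}=h^{1-\epsilon_0}$. Lemma~\ref{l:reduction} now gives $\langle K_Tf,f'\rangle=O(h^{\epsilon_0-\eps})$.
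\end{proof}

\section{Proof of Proposition~\ref{l:gap}}\label{s:gap}

Suppose that no $\kappa$ works. A diagonal argument gives a quasimode $u$, radii $\theta\to0$ with $\theta\geq h^{1/2}$, and sets $Z_0$ such that
\begin{equation}\label{e:contrary}
Z_0\text{ is covered by }\theta^{-1-o(1)}\ \theta\text{-tubes},\qquad m(Z_0)\to1.
\end{equation}
Limits along this sequence are taken along a fixed nonprincipal ultrafilter.

\subsection{Information functions}

Let $W\subset(0,1)$ be a window of positive length with rational endpoints. Put
$$
\delta_W:=\tfrac14+\tfrac12\max_{s\in W}|s-\tfrac12|<\tfrac12,\qquad \varrho_W:=(1-|W|/2)\varrho_0.
$$
Take a partition of unity $\psi_k\in S_{\delta_W}$ with bounded overlap and supports of diameter at most $h^{\delta_W}$. These supports have $d_W$-diameter $o(1)$. Pick $z_k\in\supp\psi_k$, let $\mathcal B_k$ be the $d_W$-ball of radius $\varrho_W$ about $z_k$, and define
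$$
H_W:=\sum_k\psi_k\cdot\min\big(2,\,-T^{-1}\log m(\mathcal B_k)\big)\ \in\ S_{\delta_W}.
$$

\begin{lemm}\label{l:count}
For $x,y\in[0,2)$, $\eps>0$, and $W\subsetneq W'$:
\begin{enumerate}
\item $N_W(\{H_W\leq x\})\lesssim h^{-x}$;
\item if $N_W(Z)\lesssim h^{-x}$, then $m(Z\cap\{H_W\geq x+\eps\})\lesssim h^\eps$;
\item $N_{W'}(\mathcal B\cap\{H_{W'}\leq y,\ H_W\geq x\})\lesssim h^{x-y}$ for every $W$-ball $\mathcal B$.
\end{enumerate}
\end{lemm}

\begin{proof}
If $H_W(z)\leq x$, then some ball $\mathcal B_k$ centered within $d_W$-distance $o(1)$ of $z$ has mass at least $h^x$. If $H_W(z)\geq x$, then some such ball has mass at most $h^x$.

For (1), take a maximal $\varrho_0$-separated subset. The corresponding balls have bounded overlap by (B1).

For (2), cover $Z$ by $O(h^{-x})$ balls of radius $\varrho_0/8$. Each one meeting $\{H_W\geq x+\eps\}$ has mass at most $h^{x+\eps}$.

For (3), split $\mathcal B$ into $O(1)$ pieces of $d_W$-diameter less than $(\varrho_W-\varrho_{W'})/2$. Within one piece take a maximal subset of the set in question which is $\varrho_0$-separated for $d_{W'}$. The corresponding balls have mass at least $h^y$ and bounded overlap, and they all lie in one $d_W$-ball of mass at most $h^x$.
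\end{proof}

Let $\mathbb P$ be the limit of the joint laws of the countably many functions $H_W$ under $m$. We write $H(W)=H(a,b)$ for the coordinate functions and $\mathbb E$ for expectation. Parts (1) and (2) of Lemma~\ref{l:count}, with (B2) and (B3), show that almost surely $H$ is increasing in $W$ and
\begin{equation}\label{e:subadd}
0\leq H(W)\leq|W|,\qquad H(a,c)\leq H(a,b)+H(b,c).
\end{equation}
So $H$ extends to a Lipschitz function of all windows in $[0,1]$.

\subsection{The limiting Hilbert space}

Let $\mathcal H$ be the Hilbert space ultrapower of $L^2(M)$. For a smooth function $\phi$ of finitely many coordinates, put $F_\phi:=\phi(H_{W_1},\dots,H_{W_n})$, and let $J\phi\in\mathcal H$ be the class of the sequence $\Op(F_\phi)u$. By~\eqref{e:husimi}, $J$ extends to an isometry $L^2(\mathbb P)\to\mathcal H$. Let $\mathbf U(s)$ be the unitary operator on $\mathcal H$ induced by $U(sT)$. For $|s|\leq1$ it fixes $J1$.

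\begin{lemm}\label{l:covariance}
If $s$ is rational and $W_i,W_i+s$ are windows, then
\begin{equation}\label{e:covariance}
\mathbf U(-s)J\phi\big(H(W_1),\dots,H(W_n)\big)=J\phi\big(H(W_1+s),\dots,H(W_n+s)\big).
\end{equation}
In particular the law of $H$ is invariant under shifts of windows within $[0,1]$. Moreover, for $\phi,\phi'$ as above and $0<s\leq1$,
\begin{equation}\label{e:useK}
\langle\mathbf U(s)J\phi,J\phi'\rangle=\lim\langle K_{sT}\Op(F_\phi)u,\Op(F_{\phi'})u\rangle.
\end{equation}
\end{lemm}

\begin{proof}
By continuity we may assume that the windows are rational and lie in $(0,1)$. Composing several shifts, we may assume that $s$ is small enough for~\eqref{e:egorov} to apply.

By Lemma~\ref{l:count}(1), the set $\{H_W\circ\varphi_{sT}\leq x\}$ is covered by $O(h^{-x})$ $(W+s)$-balls. By part (2),
$$
H_{W+s}\leq H_W\circ\varphi_{sT}+o(1)\quad\text{in $m$-probability}.
$$
By~\eqref{e:egorov} and~\eqref{e:husimi}, $H_W\circ\varphi_{sT}$ and $H_W$ have the same mean up to $o(1)$. Thus $\mathbb EH(W+s)\leq\mathbb EH(W)$, and by symmetry these means are equal. It follows that $H_{W+s}-H_W\circ\varphi_{sT}\to0$ in $L^2(m)$. Now~\eqref{e:covariance} follows from~\eqref{e:egorov} and~\eqref{e:husimi}.

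The same argument gives $H_W-H_W\circ\varphi_t\to0$ in $L^2(m)$, uniformly for $|t|\leq1$. Hence $U(t)$ changes $\Op(F_\phi)u$ by $o(1)$ for such $t$. So does $\chi(\Lambda-\lambda)$, which proves~\eqref{e:useK}.
\end{proof}

Let $\mathfrak h(\ell)$ be the mean of $H(W)$ for windows $W$ of length $\ell$. This is the only place where we use~\eqref{e:contrary}:

\begin{lemm}\label{l:upper}
There is $\ell_0\in(0,1]$ with $\mathfrak h(\ell_0)\leq\ell_0/2$.
\end{lemm}

\begin{proof}
Put $L:=\log(1/\theta)\to\infty$. First let $\ell_0:=\lim2L/T>0$. For windows $W$ centered at $\frac12$ and shorter than $\ell_0$ we have $N_W(Z_0)\leq h^{-\ell_0/2-o(1)}$. Lemma~\ref{l:count}(2) gives $H(W)\leq\ell_0/2$ almost surely.

Now let $L=o(T)$. Take a cutoff $0\leq q\leq1$ at scale $\theta$, equal to $1$ on $Z_0$ and supported in $e^{(1+o(1))L}$ $\theta$-tubes. By~\eqref{e:egorov} and~\eqref{e:husimi}, $\int q\circ\varphi_t\,dm\to1$ uniformly for $|t|\leq T/8$. Tile $[-T/8,T/8]$, up to a remainder of length at most $2L$, by $n\sim T/(8L)$ intervals of length $2L$ with centers $t_i$.

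By Markov's inequality, on a set of measure $1-o(1)$ all but $o(n)$ of the points $\varphi_{t_i}z$ lie in $\supp q$. By (B2) and (B3), this set is covered by
$$
C^n\,e^{(1+o(1))Ln}\,e^{2L\,o(n)}\,e^{2L}=h^{-1/8-o(1)}
$$
$[\frac38,\frac58]$-balls. Lemma~\ref{l:count}(2) gives the claim with $\ell_0=\frac14$.
\end{proof}

\subsection{Equality in the linear estimate}

For rational $0<\tau<\ell\leq1$ define
$$
A:=H(0,\ell)-H(\tau,\ell),\qquad A':=H(1-\ell,1)-H(1-\ell,1-\tau).
$$
Both take values in $[0,\tau]$ and have mean $\mathfrak h(\ell)-\mathfrak h(\ell-\tau)$.

\begin{lemm}\label{l:orthogonal}
If $x+x'<\tau$, then $J\one_{\{A\leq x\}}$ is orthogonal to $\mathbf U(-\tau)J\one_{\{A'\leq x'\}}$.
\end{lemm}

\begin{proof}
Take a small rational $\eps'>0$, and put $W':=[\eps',\ell-\eps']$ and $W:=[\tau+\eps',\ell-\eps']$. We can approximate $\one_{\{A\leq x\}}$ in $L^2(\mathbb P)$ by smooth functions $\phi$ of finitely many coordinates, supported where $H(W')-H(W)\leq x+5\eps'$. Choose $\eps\leq\eps'$ with $F_\phi\in S_{1/2-\eps}$.

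A $[\tau+\eps,1-\eps]$-ball $\mathcal B$ lies in a $W$-ball. Split the range of $H_W$ into intervals of length $\eps'$ and apply Lemma~\ref{l:count}(3), then (B3) and (B2). This gives
$$
N_{\eps,1-\eps}(\supp F_\phi\cap\mathcal B)\lesssim h^{-x-7\eps'}.
$$
The time-reversed bound holds for the approximations $\phi'$ of $\one_{\{A'\leq x'\}}$. By Lemma~\ref{l:linear}, the right-hand side of~\eqref{e:useK} with $s=\tau$ vanishes once $8\eps'<(\tau-x-x')/2$.
\end{proof}

\begin{lemm}\label{l:equality}
Almost surely $H$ is a profile. For $0<\tau\leq1$ and smooth $\phi$,
\begin{equation}\label{e:flip}
J\phi\big(H(0,\tau)\big)=\mathbf U(-1)J\phi\big(\tau-H(0,\tau)\big).
\end{equation}
\end{lemm}

\begin{proof}
For $x\in[0,\tau]$ put $v_x:=J\one_{\{A\leq x\}}$ and $v_x':=\mathbf U(-\tau)J\one_{\{A'<\tau-x\}}$. These vectors are orthogonal by Lemma~\ref{l:orthogonal}. Also $\langle v_x,J1\rangle=\|v_x\|^2$ and $\langle v'_x,J1\rangle=\|v'_x\|^2$. Therefore
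$$
\|J1-v_x-v_x'\|^2=1-\mathbb P(A\leq x)-\mathbb P(A'<\tau-x).
$$
Integrating in $x$, we get
\begin{equation}\label{e:defect}
\int_0^\tau\|J1-v_x-v'_x\|^2\,dx=2\big(\mathfrak h(\ell)-\mathfrak h(\ell-\tau)\big)-\tau .
\end{equation}
So $\mathfrak h(\ell)-\ell/2$ is nondecreasing. By Lemma~\ref{l:upper} it vanishes on $[0,\ell_0]$, and since $\mathfrak h$ is subadditive it vanishes everywhere. The two sides of the last inequality in~\eqref{e:subadd} thus have equal means. Hence $H$ is almost surely additive, that is, a profile.

Now $A=H(0,\tau)$, $A'=H(1-\tau,1)$, and~\eqref{e:defect} vanishes. Thus for almost every $x$
$$
J\one_{\{A>x\}}=\mathbf U(-\tau)J\one_{\{\tau-A'>x\}}.
$$
Integrating against $\phi'(x)$ gives $J\phi(A)=\mathbf U(-\tau)J\phi(\tau-A')$. By~\eqref{e:covariance} with $s=1-\tau$, this is~\eqref{e:flip} for rational $\tau<1$. The general case follows by continuity.
\end{proof}

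\begin{lemm}\label{l:nondeg}
With positive probability the profile $H$ is nondegenerate.
\end{lemm}

\begin{proof}
Let $e(t)$ be the derivative of $t\mapsto H(0,t)$, taken one-sided at $t=0$ and $t=1$. By the Lebesgue differentiation theorem and shift invariance, for each fixed $t$ it exists almost surely, and it has mean $\frac12$.

Applying~\eqref{e:covariance} with $s=\frac12$ to difference quotients gives
$$
\mathbf U(-\tfrac12)Je(0)=Je(\tfrac12),\qquad \mathbf U(-\tfrac12)Je(\tfrac12)=Je(1).
$$
Taking $\phi(x)=x/\tau$ in~\eqref{e:flip} and letting $\tau\to0$ gives $Je(0)=\mathbf U(-1)J(1-e(0))$. Since $J$ is injective, we conclude that
\begin{equation}\label{e:ends}
e(0)+e(1)=1\quad\text{almost surely}.
\end{equation}

Consider the event $\{e(1)>0,\ H(\frac12,1)<\frac12\}$. On it $e(0)<1$, so~\eqref{e:nondeg} holds for small $x$ and small $\zeta_1$. It then holds for all $x$ with a smaller $\zeta_1$, since $x-H(0,x)$ and $H(1-x,1)$ are nondecreasing.

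Suppose that this event has probability $0$. Then almost surely $e(1)>0$ implies $e=1$ on $[\frac12,1]$. By shift invariance, $e(\frac12)>0$ implies $e=1$ on $[0,\frac12]$. So on the event $\{e(1)>0\}$, which has positive probability, we have $e(0)=e(1)=1$. This contradicts~\eqref{e:ends}.
\end{proof}

\subsection{End of the proof of Proposition~\ref{l:gap}}

By Lemma~\ref{l:nondeg} there is a nondegenerate profile $H^*$ in the support of $\mathbb P$, for the uniform topology on profiles. Take $\eps_1$ from Lemma~\ref{l:nonlinear} and put $\eps_2:=\eps_1/10$. The event
$$
\mathcal U:=\{\sup\nolimits_W|H(W)-H^*(W)|\leq\eps_2\}
$$
has positive probability. Take a smooth function $\phi_0$ equal to $1$ within $\eps_2$ of $H^*(0,1)$ and supported within $2\eps_2$ of it. By~\eqref{e:flip} with $\tau=1$,
\begin{equation}\label{e:final}
0<\mathbb P(\mathcal U)=\big\langle J\one_{\mathcal U},J\phi_0(H(0,1))\big\rangle=\big\langle\mathbf U(1)J\one_{\mathcal U},J\phi_0(1-H(0,1))\big\rangle.
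\end{equation}

Fix a finite rational grid in $(0,1)$ which divides $[0,1]$ into intervals of length at most $\eps_2$. Approximate $\one_{\mathcal U}$ in $L^2(\mathbb P)$ by smooth functions $\phi$ of finitely many coordinates, supported where $H(W)\leq H^*(W)+2\eps_2$ for all windows with endpoints in the grid. By Lemma~\ref{l:count}(1) and (B2),
$$
N_W(\supp F_\phi)\lesssim h^{-H^*(W)-\eps_1}\quad\text{for all }W.
$$
In the same way, $\phi_0(1-H(0,1))$ is approximated by smooth functions $\phi'$ with
$$
N_{0,1}(\supp F_{\phi'})\lesssim h^{H^*(0,1)-1-\eps_1}.
$$
Lemma~\ref{l:nonlinear} and~\eqref{e:useK} give $\langle\mathbf U(1)J\phi,J\phi'\rangle=0$. So the right-hand side of~\eqref{e:final} vanishes. This contradiction proves Proposition~\ref{l:gap}.

\end{document}
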